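\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{^{\top}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\PP}{\mathsf{P}}

\begin{document}

\title[A Square-Root Barrier for $\ell_1$-Norm Minimization]
{A Square-Root Barrier for $\ell_1$-Norm Minimization and Linear Programming}
\author{Claude}
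\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\delta>0$, a basis pursuit problem with $m$ variables,
solved to relative error $m^{-1/2}$, can simulate $m^{1/2-\delta}$ steps of an
arbitrary sequential computation with small memory. Hence, unless all such
computations admit a polynomial parallel speedup, no method with parallelizable
iterations solves basis pursuit or linear programming in
$O(m^{1/2-\gamma}\log(1/\eps))$ iterations, for any $\gamma>0$. This matches the
exponent of interior-point methods. The bound covers iteratively reweighted
least squares (IRLS) methods, and it does not restrict how the algorithm accesses
its input. Without any assumption, the reduction shows that basis pursuit,
zero-sum games and packing linear programs are $\PP$-hard to approximate at
inverse-polynomial accuracy.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

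Given a matrix $A\in\R^{n\times m}$ of full row rank and a vector $b\in\R^n$,
the \emph{basis pursuit} problem is
\begin{align*}
\text{minimize } & \|s\|_1 \tag{BP}\\
\text{subject to } & As=b,\quad s\in\R^m .
\end{align*}
With the $\ell_2$ norm in place of the $\ell_1$ norm, a single linear system
would give the answer. Many algorithms for (BP) accordingly solve a sequence of
weighted least squares problems, and are judged by the length of that sequence.
Interior-point methods reach relative error $\eps$ in $O(\sqrt m\log(m/\eps))$
iterations. Their exponent $1/2$ goes back to Renegar \cite{Renegar}.

Iteratively reweighted least squares (IRLS) methods are simpler, and they often
do much better than their guarantees. Bonifaci \cite{Bonifaci} derived two such
methods by minimizing a dissipation potential, and proved bounds polynomial in
$m$ and $1/\eps$. He observed geometric convergence in experiments and raised
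the problem of improving the bounds. How few iterations can a geometrically
convergent method use in the worst case? Can any method, of IRLS type or not,
beat $\sqrt m$?

We prove that the exponent $1/2$ cannot be improved, under a standard assumption
on parallel computation. The result rests on an unconditional reduction
(Theorem~\ref{thm:main}). For each $\delta>0$, it turns a Boolean circuit with
$T$ gates, of which at most $w$ need to be stored at any time, into an instance
of (BP) with entries in $\{0,\pm1\}$ and
\[
m\le T^{2+\delta}\cdot\mathrm{poly}(w)
\]
variables. The optimal value of the instance, known to relative error
$m^{-1/2}$, determines the output of the circuit. Least squares problems can be
solved in polylogarithmic parallel time. A method with $O(m^{1/2-\gamma})$
iterations would therefore evaluate every circuit in parallel time
$T^{1-\gamma}\mathrm{poly}(w)$, using polynomially many processors. Among other
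things, this would break the time-lock puzzles based on repeated squaring
\cite{RSW}.

The lower bound (Theorem~\ref{thm:lower}) does not use an oracle model. The
algorithm may read all of $A$, use randomness, reformulate the problem, and solve
polynomially many linear systems at once in each iteration. Since (BP) is a
linear program with $2m$ inequalities, the bound applies to linear programming
as well. Some assumption is needed, because an unconditional bound of this
generality would separate $\PP$ from $\NC$. Table~\ref{tab:bounds} compares the
result with known upper bounds.

Section~\ref{sec:model} fixes the model and introduces the certificates with
which we bound the value of (BP). Section~\ref{sec:hash} constructs a nearly
optimal hash family whose collision bound has a short certificate.
Section~\ref{sec:reduction} gives the reduction, which runs the circuit inside a
hierarchy of hashed checkpoints. Section~\ref{sec:lower} derives the lower bounds.

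\emph{Related literature.}
IRLS-type methods with about $m^{1/3}$ iterations at constant accuracy were given
by Chin et al.~\cite{Chin} and by Ene and Vladu \cite{EV}. At high accuracy, Lee
and Sidford \cite{LS} replaced $\sqrt m$ by the square root of the rank, up to
logarithmic factors. The iteration lower bounds we know of are of two kinds. Some
concern particular families of interior-point methods \cite{TY,DNT,ABGJ}. The
others restrict access to the input, to first-order queries \cite{Nem,BJLLS} or
to matrix-vector products \cite{KS,DK}. Neither kind constrains a general
algorithm that is given the matrix.

Linear programming is $\PP$-hard \cite{DLR}, and so is the exact solution of
packing programs \cite{TX}. It is also $\PP$-hard to approximate the value of a
general linear program whose constraints must hold exactly \cite{Serna,Megiddo}.
In the usual gate-by-gate encoding, however, a violation of the constraints can
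double at each gate. When such an encoding of $T$ gates is written in the form
(BP), the relative gap it guarantees is only $2^{-O(T)}$. This is compatible even
with a method that needs just $O(\log(m/\eps))$ iterations.

Closer to our work are the results of Kalai, Raz and Regev \cite{KRR}, who use
no-signaling proofs to show hardness of approximate linear programming with
preprocessing, and of Feige and Kilian \cite{FK}, who simulate long computations
by refereed games. When applied to polynomial-time computations, these algebraic
encodings give programs of quasi-polynomial size. To determine the exponent we
need size $T^{2+\delta}$. The use of size-efficient reductions to compare
exponents of parallel time follows Condon \cite{Condon}.

Several of our tools are classical. The linear system is one of locally
consistent marginals, as in Sherali and Adams \cite{SA}. The hash family composes
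polynomial fingerprints, and its analysis follows a nonzero value through random
evaluations, as in the sum-check protocol \cite{LFKN}. The requirement that a
wrong history disagree with most later labels is the idea behind Schulman's tree
codes \cite{Schulman}.

\emph{Notation.}
The optimal value of (BP) is $\opt$. We write $[\mathcal P]$ for the $0/1$
indicator of a statement $\mathcal P$. We identify $\{0,1\}$ with the field
$\F_2$, whose addition is $\oplus$. In inequalities, bits are treated as real
numbers. For a bit vector $\xi$, the number of ones is $|\xi|$ and the
restriction to an index set $J$ is $\xi_J$. A map is in $\NC$ if it is computed
by uniform Boolean circuits of polynomial size and polylogarithmic depth.

\begin{table}
\begin{center}
\begin{tabular}{l|l}
\textbf{Result} & \textbf{Iterations}\\ \hline
Dissipation minimization \cite{Bonifaci} & $O(m^2\eps^{-2})$\\
Chin et al.~\cite{Chin} & $\tilde O(m^{1/3}\eps^{-8/3})$\\
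Ene and Vladu \cite{EV} & $\tilde O(m^{1/3}\eps^{-2/3}+\eps^{-2})$\\
Interior-point method \cite{Renegar} & $O(m^{1/2}\log(m/\eps))$\\ \hline
Theorem~\ref{thm:lower}, under assumption (S) &
not $O(m^{1/2-\gamma})$, already for $\eps=m^{-1/2}$
\end{tabular}
\bigskip
\caption{Worst-case bounds for solving (BP) to relative error $\eps$}
\label{tab:bounds}
\end{center}
\end{table}

\section{Parallel methods and local certificates}
\label{sec:model}

\subsection{Assumptions on the model of computation}

\begin{definition}
\label{def:method}
A \emph{$D(m)$-iteration method} for (BP) with error $\eps(m)$ is a family of
randomized Boolean circuits with the following property. On rational instances
with $m$ variables and bit size $S$, the circuit has size $S^{O(1)}$ and depth
$D(m)(\log S)^{O(1)}$, and with probability at least $2/3$ it outputs a number in
$[\opt,(1+\eps(m))\opt]$.
\end{definition}

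The definition covers any scheme that stores polynomially many bits and performs
$D(m)$ iterations, each of them in $\NC$. Matrix products, inverses and ranks
over the rationals are in $\NC$ \cite{Csanky,Mulmuley}. In particular, so are
weighted least squares solutions and Newton steps.

The problem we reduce from is circuit evaluation. An instance is a sequence of
gates $1,\dots,T$, each a Boolean function of at most two earlier gates. Input
bits are gates with no arguments. We denote by $\tau\in\F_2^T$ the vector of gate
values; the output is $\tau_T$. The gates that are \emph{live} at time $t$ are
\[
W_0=\emptyset,\qquad
W_t=\{t\}\cup\{j<t : j \text{ is an argument of some gate } t'>t\}.
\]
Thus the arguments of gate $t$ lie in $W_{t-1}$, and
$W_t\subseteq W_{t-1}\cup\{t\}$. The \emph{width} of the circuit is
$w=\max_t|W_t|$. Our lower bound uses the following assumption.
\begin{enumerate}
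\item[(S)] There are no constants $\gamma>0$ and $C$ such that circuit evaluation
is solved, with error probability at most $1/3$, by randomized Boolean circuits
of polynomial size and depth $C\,T^{1-\gamma}w^{C}$.
\end{enumerate}

\begin{remark}
Applying a polynomial-time function on $\kappa$ bits $t$ times in succession
gives a circuit with $t\cdot\mathrm{poly}(\kappa)$ gates and width
$\mathrm{poly}(\kappa)$. If (S) failed, then for $t$ a sufficiently large
polynomial in $\kappa$, every such iteration could be computed in depth
$t^{1-\gamma/2}$ and polynomial size. So (S) holds as soon as one function is
inherently sequential under iteration. This is conjectured for squaring modulo an
RSA integer \cite{RSW} and for cryptographic hash functions; see \cite{BBBF}.
\end{remark}

\subsection{Views and certificates}

\begin{definition}
A \emph{view} on $\F_2^T$ is an $\F_2$-linear map $V:\F_2^T\to\F_2^d$. Its
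\emph{size} is $2^d$. For a list $\cV$ of views, $\cC(\cV)$ is the cone of all
functions
\[
\sigma\mapsto\sum_{V\in\cV}g_V(V(\sigma)),\qquad
\text{with each } g_V \text{ real-valued and nonnegative}.
\]
We write $\cV^i$ for the list of all $i$-tuples of views in $\cV$, with
repetitions allowed. Each tuple is regarded as a single view.
\end{definition}

Membership in $\cC(\cV)$ certifies that a function is nonnegative. When $\cV$ is
understood, we write $f\preceq_i g$ if $g-f\in\cC(\cV^i)$. Three rules follow
directly from the definition.
\begin{itemize}
\item The relation $\preceq_i$ is transitive, is preserved by nonnegative linear
combinations, and implies $\preceq_{i+1}$.
\item If $f\preceq_i g$ and $0\preceq_j h$, then $fh\preceq_{i+j}gh$.
\item The cones are invariant under any translation
$\sigma\mapsto\sigma\oplus\tau$, because
$V(\sigma\oplus\tau)=V(\sigma)\oplus V(\tau)$.
\end{itemize}
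The last rule lets us use certificates that depend on the gate values $\tau$,
although the reduction has to choose the views without knowing $\tau$.

A list of views gives rise to a linear system. It has a real variable $s_{V,a}$
for each view $V:\F_2^T\to\F_2^d$ in the list and each $a\in\F_2^d$. For
$\zeta\in\F_2^d$, let $\hat s_V(\zeta)=\sum_a(-1)^{\zeta\cdot a}s_{V,a}$. The
equations are
\begin{equation}
\label{eq:consistent}
\hat s_V(0)=1\ \text{ for all } V,\qquad
\hat s_V(\zeta)=\hat s_{U}(\zeta')\ \text{ whenever } V\tp\zeta=U\tp\zeta' .
\end{equation}
After halving the equations with $U=V$, all coefficients are in $\{0,\pm1\}$.

\begin{lemma}
\label{lem:functional}
For each $\sigma\in\F_2^T$, the vector $s_{V,a}=[V(\sigma)=a]$ satisfies
\eqref{eq:consistent}. Conversely, if $s$ satisfies \eqref{eq:consistent}, there
is a linear functional $\E_s$ on the real functions on $\F_2^T$ that maps each
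indicator $[V(\sigma)=a]$ to $s_{V,a}$.
\end{lemma}
\begin{proof}
Let $\chi_\alpha(\sigma)=(-1)^{\alpha\cdot\sigma}$. For the first vector we have
$\hat s_V(\zeta)=\chi_{V\tp\zeta}(\sigma)$, which gives \eqref{eq:consistent}.
For the converse, recall that the functions $\chi_\alpha$ form a basis. Set
$\E_s\chi_{V\tp\zeta}=\hat s_V(\zeta)$, which is unambiguous by
\eqref{eq:consistent}, and let $\E_s$ vanish on the rest of the basis. Since
$[V(\sigma)=a]=2^{-d}\sum_\zeta(-1)^{\zeta\cdot a}\chi_{V\tp\zeta}(\sigma)$, the
claim follows by Fourier inversion.
\end{proof}

\section{A hash family with local certificates}
\label{sec:hash}

We need $Q$ linear hash functions, each with $Q$ values, such that a nonzero
vector is mapped to zero by very few of them. Evaluating a polynomial at the
points of a field achieves this. But the argument that a polynomial has few roots
involves all of its coefficients, and a view that contains them all is
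exponentially large. The next theorem gives almost the same parameters with views
of polynomial size.

\begin{theorem}
\label{thm:hash}
Fix a power of two $p\ge32$. For each integer $N_0\ge1$ there is an integer $N$
with $\max\{N_0,p^p\}\le N\le\max\{N_0^8,p^p\}$ for which the following holds.
Let
\[
Q=N^{2p^2},\qquad \rho=Q^{-1+5/p}.
\]
There are linear maps $h_1,\dots,h_Q:\F_2^N\to\F_2^{\log_2Q}$ and a list of at
most $Q^3$ views on $\F_2^N$, each of size at most $Q^4$, such that:
\begin{enumerate}
\item[(a)] each coordinate $\xi_j$ and each hash value $h_x(\xi)$ is a function
of a single view;
\item[(b)] $[h_x(\xi)\ne0]\preceq_1|\xi|$ for each $x$;
\item[(c)] $\xi_jK(\xi)\preceq_1\rho\,\xi_j$ for each $j$, where
$K(\xi)=Q^{-1}\sum_x[h_x(\xi)=0]$.
\end{enumerate}
The maps and the views can be computed in $\NC$ from $N_0$ written in unary.
\end{theorem}

\subsection{Construction}

Let $r\ge p$ be the least power of two with $r^{r^2/p}\ge N_0$, and set
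\[
L=r^2,\qquad \ell=L/p,\qquad N=r^\ell,\qquad q=L^p .
\]
If $r=p$, then $N=p^p$. Otherwise $(r/2)^{r^2/(4p)}<N_0$ and $r\le(r/2)^2$, so
$N\le N_0^8$. Note that $q^L=Q$. Let $\F\supseteq\F_2$ be the field with $q$
elements. We index the hash functions by \emph{seeds}
$x=(x_1,\dots,x_L)\in\F^L$.

Take a complete $r$-ary tree of depth $\ell$ with leaves $1,\dots,N$. Given a
seed, we attach to each vertex $u$ some $\F$-valued linear forms $\alpha_{u,i}$
and $\beta_{u,i}$ in $\xi$. Set $\beta_{u,i}=0$ for $i\le0$. For a leaf $j$, set
$\alpha_{j,0}=\xi_j$ and $\alpha_{j,i}=0$ for $i\ge1$. For an internal vertex $u$,
set $\alpha_{u,0}=0$ and call its children $u(0),\dots,u(r-1)$. The other forms
are defined for $i=1,\dots,L$ by
\begin{equation}
\label{eq:forms}
\beta_{u,i}=\sum_{i'=0}^{i-1}\alpha_{u,i'}\,x_i^{\,i'}\quad(\text{all }u),
\qquad
\alpha_{u,i}=\sum_{c=0}^{r-1}\sum_{d=1}^{r}\beta_{u(c),\,i-d}\;x_i^{\,cr+d-1}
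\quad(u\text{ internal}).
\end{equation}
Each form in \eqref{eq:forms} is a polynomial in $x_i$ of degree less than $L$.
Its \emph{coefficients} are at most $L$ earlier forms, which depend on the seed
only through $x_1,\dots,x_{i-1}$. The hash function is
\[
h_x(\xi)=(\alpha_{\mathrm{root},1},\dots,\alpha_{\mathrm{root},L})\in\F^L .
\]

\begin{remark}
Every seed symbol is used at every level of the tree. A nonzero value keeps
moving up the tree unless the seed symbols are zeros of the polynomials it meets.
So a collision requires almost all $L$ symbols to be zeros, and this can be
checked one polynomial at a time.
\end{remark}

\subsection{Following a nonzero value}

Fix a leaf $j$, and let $j=u_0,u_1,\dots,u_\ell$ be its path to the root. A
\emph{pattern} $\pi\in\{0,1\}^L$ drives the following automaton. The automaton
has a level $e$, initially $0$, and is either \emph{waiting} or \emph{climbing},
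initially waiting. At step $i$ it names a form, called the $i$th \emph{probe},
and then reads $\pi_i$.
\begin{itemize}
\item If it is waiting, the probe is $\beta_{u_e,i}$. If $\pi_i=1$ and $e<\ell$,
it starts a climb.
\item If it is climbing, the probe is $\alpha_{u_{e+1},i}$. If $\pi_i=1$, the
climb succeeds and the automaton waits at level $e+1$. If $\pi_i$ is the $r$th
zero of this climb, the climb fails and the automaton waits at level $e$.
\end{itemize}
In all other cases its level and mode do not change. Which form is the $i$th
probe depends only on $j$ and $\pi_1,\dots,\pi_{i-1}$. We call $\pi$ \emph{slow}
if the automaton never reaches level $\ell$. We say that $(x,\xi)$ \emph{agrees}
with $\pi_1\cdots\pi_i$ if, for each $i'\le i$, the $i'$th probe is nonzero
exactly when $\pi_{i'}=1$. Each pair $(x,\xi)$ agrees with exactly one string of
each length $i\le L$.

\begin{lemma}
\label{lem:automaton}
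\begin{enumerate}
\item[(i)] If $\xi_j=1$ and $(x,\xi)$ agrees with $\pi_1\cdots\pi_{i-1}$, then
some coefficient of the $i$th probe is nonzero.
\item[(ii)] If $h_x(\xi)=0$, then the pattern with which $(x,\xi)$ agrees is
slow.
\item[(iii)] A slow pattern contains at most $3L/p$ ones.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) While the automaton waits at level $0$, one coefficient is
$\alpha_{j,0}=1$. While it waits at level $e>0$, one coefficient is the nonzero
probe $\alpha_{u_e,i'}$ with which it reached that level. While it climbs, one
coefficient is the nonzero probe $\beta_{u_e,i'}$ that started the climb, since
$1\le i-i'\le r$.

(ii) The automaton reaches level $\ell$ only through a nonzero probe
$\alpha_{\mathrm{root},i}$, which is a coordinate of $h_x(\xi)$.

(iii) Each one in a slow pattern starts a climb or completes a successful climb.
Fewer than $\ell$ climbs succeed. At most $L/r=r$ climbs fail, since each of them
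takes $r$ steps, and at most one climb is unfinished. So there are at most
$2(\ell-1)+r+1\le 3L/p$ ones, where we used $r\le L/p$.
\end{proof}

\subsection{Certifying the collision bound}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
Let $\xi^{(j)}=(\xi_1,\dots,\xi_j,0,\dots,0)$. We use two kinds of views.
\begin{itemize}
\item For each $j$ and $x$, the pair $(\xi_j,h_x(\xi^{(j-1)}))$.
\item For each $j$, $x$, pattern $\pi$ and $i\in\{1,\dots,L\}$, the tuple made of
$\xi_j$, the $L$ probes, the coefficients of the $i$th probe, and $h_x(\xi)$.
\end{itemize}
There are $NQ(1+2^LL)\le Q^3$ views, each of size at most $2q^{3L}\le Q^4$. Both
$L$ and $q$ are polylogarithmic in $N$. The coefficient of $\xi_j$ in any form is
therefore found in polylogarithmic time, by running \eqref{eq:forms} along the
path from $j$ to the root. So the construction is in $\NC$.

Property (a) is immediate. For (b), the function
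\[
\xi_j+[h_x(\xi^{(j-1)})\neq0]-[h_x(\xi^{(j)})\ne0]
\]
is nonnegative, and by linearity it depends only on a view of the first kind.
Summing over $j$ gives (b).

For (c), fix $j$. For a string $\pi$ of length at most $L$, define
\[
E_\pi(\xi)=\xi_j\cdot\Pr_x\big((x,\xi)\text{ agrees with }\pi\big),
\]
where $x$ is uniform in $\F^L$. This is an average of nonnegative functions of
single views, so $0\preceq_1E_\pi$. Now let $\pi$ have length $i-1<L$. Since
$E_\pi=E_{\pi0}+E_{\pi1}$, we have $E_{\pi1}\preceq_1E_\pi$. Moreover,
$(L/q)E_\pi-E_{\pi0}$ is the average over $x_1,\dots,x_{i-1}$ of
\[
\xi_j\cdot[(x,\xi)\text{ agrees with }\pi]\cdot
\Big(\frac Lq-\Pr_{x_i}(\text{the $i$th probe is zero})\Big).
\]
For fixed $x_1,\dots,x_{i-1}$, this expression depends only on $\xi_j$, the first
$i-1$ probes and the coefficients of the $i$th probe. These all belong to one view
of the second kind. The expression is nonnegative by
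Lemma~\ref{lem:automaton}(i), because a nonzero polynomial of degree less than
$L$ has fewer than $L$ zeros. Hence $E_{\pi0}\preceq_1(L/q)E_\pi$. By induction
on the length,
\begin{equation}
\label{eq:pattern}
E_\pi\preceq_1(L/q)^{z}\,\xi_j\qquad\text{if $\pi$ contains $z$ zeros.}
\end{equation}

Next, summing over patterns of length $L$, we have the identity
\[
\sum_{\pi\text{ slow}}E_\pi-\xi_jK
=\frac1Q\sum_{x}\sum_{\pi}\xi_j\,[(x,\xi)\text{ agrees with }\pi]\,
\big([\pi\text{ is slow}]-[h_x(\xi)=0]\big).
\]
Each term on the right depends on one view and is nonnegative by
Lemma~\ref{lem:automaton}(ii). Together with \eqref{eq:pattern} and
Lemma~\ref{lem:automaton}(iii), this gives
\[
\xi_jK\preceq_1 2^L(L/q)^{(1-3/p)L}\,\xi_j .
\]
Since $2\le L=q^{1/p}$, the constant is at most
$Q^{1/p-(1-1/p)(1-3/p)}\le\rho$.
\end{proof}

\section{Reduction from circuit evaluation to basis pursuit}
\label{sec:reduction}

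\begin{theorem}
\label{thm:main}
For every $\delta>0$ there are a constant $C$ and an $\NC$ map with the following
property. Given a circuit with $T$ gates and width $w$, the map produces an
integer $\theta$ and an instance $(A,b)$ of \textup{(BP)} with entries in
$\{0,\pm1\}$ and $m\le C\,T^{2+\delta}w^C$ variables, such that:
\begin{itemize}
\item if the circuit outputs $1$, then $\opt=\theta$;
\item if the circuit outputs $0$, then $\opt>(1+m^{-1/2})\,\theta$.
\end{itemize}
\end{theorem}

We first describe the idea. A nonnegative solution of \eqref{eq:consistent}
resembles a probability distribution on assignments to the gates. Part of its
mass may lie on wrong assignments, and we must keep this part from growing
exponentially with time. Suppose that over a short interval it grows by a factor
of at most $1+\lambda$. Over $Q$ such intervals, one expects the factor to be
about $1+Q\lambda$.

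To do better, we keep the state at the start as a checkpoint. During the $i$th
interval we run a separate copy of the system for each value of the $i$th hash of
the checkpoint. Mass with a wrong checkpoint can then affect the correct mass only
in the few intervals where the two share a copy. So $\lambda$ grows only by a tiny
power of $Q$, while the time is multiplied by $Q$ and the size by $Q^2$.
Repeating this step gives the exponent $2$.

\subsection{The instance}
\label{sec:instance}

\emph{Parameters.}
Let $k_0=\lceil768/\delta\rceil$, and fix a power of two $p\ge32k_0$. Apply
Theorem~\ref{thm:hash} with
$N_0=\max\{k_0w,\lceil T^{1/(2p^2k_0)}\rceil\}$. Then
\[
T^{1/k_0}\le Q\le O(T^{8/k_0}w^{16p^2}),
\]
where the implied constant depends only on $\delta$. Let $k\ge1$ be the least
integer with $Q^k\ge T$, so that $k\le k_0$ and $Q^k\le TQ$. The instance will
have
\begin{equation}
\label{eq:m}
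m=Q^{2k+94}\le T^2Q^{96}\le C\,T^{2+\delta}w^C
\end{equation}
variables. By appending gates that copy the output, which does not change the
width, we may assume from now on that $T=Q^k$. Set
\[
\eta=Q^{-3},\qquad \Gamma=Q^{6/p},\qquad
\lambda_d=Q^{-2}\,\Gamma^{k-d}\quad(0\le d\le k).
\]
Since $Q^{1/p}=N^{2p}\ge160N$ and $p\ge32k$, we have
\begin{equation}
\label{eq:numbers}
8N\rho^4\le\eta,\qquad 8NQ\rho\le\Gamma/20,\qquad \Gamma\ge20,\qquad
Q^{-2}\le\lambda_d\le Q^{-1},\qquad 30\cdot4^k<Q .
\end{equation}

Let $\sigma\in\F_2^T$ denote an arbitrary assignment to the gates. For a set $J$
of at most $N$ gates, we regard $\sigma_J$ as an element of $\F_2^N$ by padding
it with zeros. Composing $\sigma\mapsto\sigma_J$ with the views of
Theorem~\ref{thm:hash} gives views on $\F_2^T$, which we call the \emph{views of
$J$}.

\emph{Checkpoints.}
Take a complete $Q$-ary tree of depth $k$. To each node $v$ we assign a time
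interval, an \emph{entry set} $J_v$ and an \emph{exit set} $O_v$ of gates, and a
view $H_v$ called its \emph{label}. The root has the interval $(0,T]$, the entry
set $\emptyset$, the exit set $\{T\}$ and the empty label. The interval of an
internal node $v$ is cut into $Q$ equal parts $(t_{i-1},t_i]$. Its $i$th child
$vi$ receives the $i$th part, together with
\begin{equation}
\label{eq:children}
J_{vi}=J_v\cup W_{t_{i-1}},\qquad O_{vi}=J_v\cup W_{t_i},\qquad
H_{vi}(\sigma)=\big(H_v(\sigma),\,h_i(\sigma_{J_v})\big).
\end{equation}
At depth $d$, the sets have at most $dw\le N$ elements and the label has size
$Q^d$. A node $v$ with interval $(t,t']$ satisfies
\begin{equation}
\label{eq:sets}
W_t\subseteq J_v,\qquad W_{t'}\subseteq O_v\subseteq J_v\cup W_{t'} .
\end{equation}
The leaves have the intervals $(t-1,t]$, one for each gate $t$.

\emph{Views.}
Let $\cV_v$ list the views of $J_v$, of $O_v$, and of the exit sets of the
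children of $v$, if any. It has at most $(Q+2)Q^3\le Q^5$ members. Define
\[
\cU_v=\big((H_v,V): V\in\cV_v^9\big).
\]
The \emph{gate view} of $t$ consists of $\sigma_t$ and the values that $\sigma$
gives to the arguments of $t$. Let $\cU$ be the concatenation of all the lists
$\cU_v$ and the $T$ gate views, and let $\theta$ be its length. The tree has at
most $2Q^k$ nodes, so
\begin{equation}
\label{eq:theta}
\theta\le3Q^{k+45},
\end{equation}
and each view in $\cU$ has size at most $Q^{k+36}$.

\emph{Equations.}
Let $\varphi_t(\sigma)$ indicate that $\sigma$ violates gate $t$, that is, that
$\sigma_t$ differs from the value the gate computes from its arguments in
$\sigma$. The system $As=b$ consists of \eqref{eq:consistent} for the list $\cU$,
together with
\begin{equation}
\label{eq:gates}
\E_s\varphi_t=0\quad(t=1,\dots,T),\qquad \E_s\sigma_T=1 .
\end{equation}
Each left-hand side in \eqref{eq:gates} is simply a sum of some of the variables
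of one gate view. There are at most $3Q^{2k+81}$ variables, and we add zero
columns to bring their number to $m$.

The system can be written down in $\NC$. By rank computations, also in $\NC$, we
test its solvability and delete each row that depends on earlier rows. If the
system is unsolvable, then the circuit outputs $0$ by the next lemma. In that case
we output instead the single equation $s_1=1$, with $\theta=0$.

\begin{lemma}
\label{lem:complete}
Every solution $s$ of \eqref{eq:consistent} for $\cU$ has
$\|s\|_1=\theta+2\nu(s)$, where $\nu(s)=\sum_{V,a}\max\{-s_{V,a},0\}$. If
$\tau_T=1$, then the system is solvable and $\opt=\theta$.
\end{lemma}
\begin{proof}
The variables of each view sum to $1$, which gives the first claim. If
$\tau_T=1$, the nonnegative vector $s_{V,a}=[V(\tau)=a]$ satisfies
\eqref{eq:consistent} and \eqref{eq:gates}.
\end{proof}

\subsection{Approximate indicators of error}

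For the analysis, let $\xi=\sigma\oplus\tau$ be the vector of errors of $\sigma$.
By translation invariance, certificates in $\xi$ are also certificates in
$\sigma$. For a set $J$ of at most $N$ gates, define
\[
K_J=K(\xi_J),\qquad Z_J=K_J^4,\qquad D_J=1-Z_J .
\]
The function $D_J$ takes values in $[0,1]$. It vanishes if $\sigma$ is correct on
$J$, and it is close to $1$ otherwise. From now on we write $\preceq$ for
$\preceq_9$.

\begin{lemma}
\label{lem:calculus}
Let $J\subseteq J'$ be sets of at most $N$ gates, and let $c_i=[h_i(\xi_J)=0]$.
With respect to any list that contains the views of $J$ and $J'$,
\begin{gather}
0\preceq_1c_i\preceq_11,\qquad 0\preceq_4Z_J,\qquad
0\preceq_4D_J\preceq_44|\xi_J|, \label{eq:basic}\\
4|\xi_J|\,Z_{J'}\preceq\eta D_J,\qquad D_JZ_{J'}\preceq\eta D_J,\qquad
(1-c_i)Z_{J'}\preceq\eta D_J, \label{eq:small}\\
(1-\eta)D_J\preceq D_{J'}, \label{eq:monotone}\\
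\textstyle\sum_{i=1}^Qc_iD_J\preceq(\Gamma/20)\,D_J . \label{eq:few}
\end{gather}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:hash}(a), each of $c_i$, $K_J$ and $\xi_j$ for $j\in J$ lies
between $0$ and $1$ in the order $\preceq_1$. Hence
$0\preceq_eK_J^e\preceq_e1$ for $e=1,\dots,4$. Averaging
Theorem~\ref{thm:hash}(b) over the seeds gives $1-K_J\preceq_1|\xi_J|$. Therefore
\[
D_J=(1-K_J)(1+K_J+K_J^2+K_J^3)\preceq_44(1-K_J)\preceq_44|\xi_J|,
\]
which completes \eqref{eq:basic}.

Let $j\in J$. Multiplying Theorem~\ref{thm:hash}(c) for the set $J'$ by
$\rho^3+\rho^2K_{J'}+\rho K_{J'}^2+K_{J'}^3$ gives
\begin{equation}
\label{eq:fourth}
\xi_jZ_{J'}\preceq_4\rho^4\xi_j .
\end{equation}
The case $J'=J$ yields $\xi_j/2\preceq(1-\rho^4)\xi_j\preceq\xi_jD_J\preceq D_J$.
Summing over $j$, we get
\begin{equation}
\label{eq:weight}
|\xi_J|\preceq2ND_J .
\end{equation}
By \eqref{eq:fourth}, \eqref{eq:weight} and \eqref{eq:numbers},
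$4|\xi_J|Z_{J'}\preceq8N\rho^4D_J\preceq\eta D_J$. The other two claims of
\eqref{eq:small} follow from this one, since $D_J\preceq_44|\xi_J|$ and
$1-c_i\preceq_14|\xi_J|$. Next,
\[
(1-\eta)D_J\preceq D_J-D_JZ_{J'}=D_JD_{J'}\preceq D_{J'},
\]
which is \eqref{eq:monotone}. Finally, by Theorem~\ref{thm:hash}(c),
\[
\textstyle\sum_ic_iD_J=QK_JD_J\preceq4QK_J|\xi_J|\preceq4Q\rho|\xi_J|
\preceq8NQ\rho\,D_J,
\]
and \eqref{eq:few} follows from \eqref{eq:numbers}.
\end{proof}

\subsection{Bounds on the growth of errors}

For a node $v$ at depth $d$, define
\[
P_v=[H_v(\xi)=0],\qquad F_v=P_v\big((1+\lambda_d)D_{J_v}-D_{O_v}\big).
\]
Note that $|F_v|\le2$. The inequality $\E_sF_v\ge0$ would say that, within the
copy that carries the correct label, the wrong mass grows by a factor of at most
$1+\lambda_d$ during the interval of $v$.

In the next two proofs, $\preceq$ refers to the list $\cV_v$. Both $P_v$ and
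$1-P_v$ are nonnegative functions of the label $H_v$. So if $0\preceq g$, then
$P_v\,g$ and $(1-P_v)\,g$ belong to $\cC(\cU_v)$.

\begin{lemma}
\label{lem:leaf}
If $v$ is the leaf of gate $t$, then $F_v+4\varphi_t\in\cC(\cU_v)$.
\end{lemma}
\begin{proof}
Write $J=J_v$ and $O=O_v$. By \eqref{eq:sets}, the set $I$ of arguments of $t$ is
contained in $J$, and $t\in O\subseteq J\cup\{t\}$. If $\sigma$ is correct on $I$
and does not violate gate $t$, then it is correct at $t$. So the function
$|\xi_I|+\varphi_t-\xi_t$ is nonnegative. Like $\varphi_t$, it depends on at most
three coordinates, all in $J\cup O$. By Theorem~\ref{thm:hash}(a), it follows that
$0\preceq_3\varphi_t$ and $|\xi_O|\preceq_32|\xi_J|+\varphi_t$. Using
\eqref{eq:basic} and \eqref{eq:small}, we obtain
\begin{align*}
D_O=D_OD_J+D_OZ_J
&\preceq D_J+4|\xi_O|Z_J\\
&\preceq D_J+8|\xi_J|Z_J+4\varphi_tZ_J\\
&\preceq(1+2\eta)D_J+4\varphi_t .
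\end{align*}
Since $2\eta\le\lambda_k$, this shows that $F_v+4P_v\varphi_t\in\cC(\cU_v)$. It
remains to add $4(1-P_v)\varphi_t$.
\end{proof}

\begin{lemma}
\label{lem:internal}
If $v$ is an internal node, there are weights $\mu_1,\dots,\mu_Q\in[1,4]$ such
that
\[
F_v-\sum_{i=1}^Q\mu_iF_{vi}\in\cC(\cU_v).
\]
\end{lemma}
\begin{proof}
Let $v$ have depth $d$, and put $\lambda=\lambda_{d+1}$, so that
$\lambda_d=\Gamma\lambda$. With $t_0,\dots,t_Q$ as in \eqref{eq:children}, write
\[
D_i=D_{J_v\cup W_{t_i}},\qquad Z_i=1-D_i,\qquad \Delta_i=D_i-D_0,\qquad
c_i=[h_i(\xi_{J_v})=0].
\]
By \eqref{eq:sets}, $D_0=D_{J_v}$. By \eqref{eq:children}, $F_{vi}=P_vf_i$, where
\[
f_i=c_i\big((1+\lambda)D_{i-1}-D_i\big).
\]
We start from the identity
\begin{equation}
\label{eq:split}
\Delta_i-\Delta_{i-1}+f_i=(1-c_i)(Z_{i-1}-Z_i)+\lambda\,c_iD_{i-1}.
\end{equation}

The first term on the right concerns mass whose checkpoint has a wrong hash. This
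mass is already counted as wrong, so it contributes almost nothing. Indeed, by
\eqref{eq:basic} and \eqref{eq:small},
\[
(1-c_i)(Z_{i-1}-Z_i)\preceq(1-c_i)Z_{i-1}\preceq\eta D_0 .
\]
We split the second term according to whether the checkpoint is wrong:
\begin{align*}
c_iD_{i-1}=c_iD_{i-1}D_0+c_iD_{i-1}Z_0
&\preceq c_iD_0+D_{i-1}Z_0\\
&=c_iD_0+\Delta_{i-1}+D_0Z_{i-1}\\
&\preceq c_iD_0+\Delta_{i-1}+\eta D_0 .
\end{align*}
In the first inequality, the difference of the two sides is
$c_iZ_{i-1}D_0+(1-c_i)D_{i-1}Z_0$, which lies in $\cC(\cV_v^9)$ by
\eqref{eq:basic}. The second inequality is \eqref{eq:small}. Substituting both
bounds in \eqref{eq:split}, we get
\[
\Delta_i-(1+\lambda)\Delta_{i-1}+f_i\preceq\lambda\,c_iD_0+2\eta D_0 .
\]

Multiply this by $(1+\lambda)^{Q-i}$, which lies in $[1,3]$ because
$\lambda\le1/Q$, and sum over $i$. The terms in $\Delta$ telescope, and
$\Delta_0=0$. By \eqref{eq:few} and $Q\eta\le\lambda$,
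\[
\Delta_Q+\sum_i(1+\lambda)^{Q-i}f_i
\preceq3\lambda\sum_ic_iD_0+6Q\eta D_0
\preceq\Big(\frac{3\Gamma}{20}+6\Big)\lambda D_0 .
\]
By \eqref{eq:sets} and \eqref{eq:monotone},
$(1-\eta)D_{O_v}\preceq D_Q=D_0+\Delta_Q$. Hence
\[
(1-\eta)D_{O_v}+\sum_i(1+\lambda)^{Q-i}f_i
\preceq\Big(1+\Big(\frac{3\Gamma}{20}+6\Big)\lambda\Big)D_0
\preceq(1-\eta)(1+\Gamma\lambda)D_0 .
\]
The last step holds because $(1-\eta)(1+\Gamma\lambda)\ge1+(\Gamma-2)\lambda$ and
$\Gamma\ge20$. Dividing by $1-\eta$ and multiplying by $P_v$ proves the lemma,
with $\mu_i=(1+\lambda)^{Q-i}/(1-\eta)$.
\end{proof}

\subsection{The gap}

\begin{proposition}
\label{prop:certificate}
Let $Y=10\cdot4^kQ$. If $\tau_T=0$, there are numbers $y_{V,a}\in[0,Y]$,
$\omega_t\in[0,4^{k+1}]$ and $\kappa\in[1/2,1]$ such that, for all
$\sigma\in\F_2^T$,
\begin{equation}
\label{eq:certificate}
\sum_{V\in\cU}\sum_ay_{V,a}\,[V(\sigma)=a]
=\sum_{t=1}^T\omega_t\,\varphi_t(\sigma)-\kappa\,\sigma_T .
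\end{equation}
\end{proposition}
\begin{proof}
For each node $v$, let $G_v\in\cC(\cU_v)$ be the function in
Lemma~\ref{lem:leaf} or Lemma~\ref{lem:internal}. Then $G_v\le2+8Q\le10Q$
pointwise. Write $G_v$ as a nonnegative combination of the indicators
$[V(\sigma)=a]$ with $V\in\cU_v$, omitting those that are identically zero.
Evaluating at a point where an indicator equals $1$ shows that its coefficient is
at most $10Q$.

Let $M_v\le4^k$ be the product of the weights $\mu_i$ along the path from the
root to $v$. In the sum $\sum_vM_vG_v$, every $F_v$ cancels except that of the
root. So
\[
\sum_vM_vG_v=F_{\mathrm{root}}+\sum_t\omega_t\varphi_t ,
\]
where $\omega_t=4M_v$ for the leaf $v$ of gate $t$. Distinct nodes use distinct
entries of the list $\cU$, so the left-hand side has the required form, with
coefficients at most $Y$.

Since $D_\emptyset=0$, we have $F_{\mathrm{root}}=-D_{\{T\}}$. The function
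$D_{\{T\}}$ depends only on $\xi_T$ and vanishes when $\xi_T=0$. By
Theorem~\ref{thm:hash}(c), its value $\kappa$ at $\xi_T=1$ is at least
$1-\rho^4\ge1/2$. Finally, $\xi_T=\sigma_T$ because $\tau_T=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The size bound is \eqref{eq:m}, and the case $\tau_T=1$ is
Lemma~\ref{lem:complete}. Suppose that $\tau_T=0$, and let $s$ satisfy
\eqref{eq:consistent} and \eqref{eq:gates}. Applying $\E_s$ to
\eqref{eq:certificate} gives
\[
-Y\nu(s)\le\sum_{V,a}y_{V,a}\,s_{V,a}=-\kappa\le-\frac12 .
\]
By Lemma~\ref{lem:complete}, $\opt\ge\theta+1/Y$. By \eqref{eq:theta} and
\eqref{eq:numbers},
\[
\frac{1}{Y\theta}\ge\frac{1}{30\cdot4^k\,Q^{k+46}}>Q^{-k-47}=m^{-1/2}. \qedhere
\]
\end{proof}

\section{Lower bounds on the iteration complexity}
\label{sec:lower}

\subsection{Basis pursuit and linear programming}

\begin{theorem}
\label{thm:lower}
Assume \textup{(S)}. For no $\gamma>0$ is there an $O(m^{1/2-\gamma})$-iteration
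method for \textup{(BP)} with error $m^{-1/2}$. More generally, if
$0<\gamma<a\le1/2$, there is no $O(m^{a-\gamma})$-iteration method with error
$m^{-a}$. This holds even for instances with entries in $\{0,\pm1\}$.
\end{theorem}
\begin{proof}
It suffices to prove the general claim. Suppose that such a method exists. Given
a circuit, apply Theorem~\ref{thm:main} with $\delta=\gamma$, and add zero
columns until there are $m'=\lceil m^{1/(2a)}\rceil$ variables. Since
$(m')^{-a}\le m^{-1/2}$, a correct answer of the method is at most
$(1+m^{-1/2})\theta$ exactly when the circuit outputs $1$. The number of
iterations is
\[
O\big((m')^{a-\gamma}\big)\le O\big(m^{1/2-\gamma}\big)
\le O\big(T^{(2+\gamma)(1/2-\gamma)}w^C\big)\le O\big(T^{1-3\gamma/2}w^C\big).
\]
As $w\le T$, the instance has bit size $T^{O(1)}$. The whole computation thus has
polynomial size and depth $O(T^{1-\gamma}w^C)$, contrary to (S).
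\end{proof}

\begin{remark}
We recall why the exponent $1/2$ is attained, whatever the conditioning of $A$.
The dual of (BP) is to maximize $b\tp y$ subject to $\|A\tp y\|_\infty\le1$. By
symmetry, its analytic center is $y=0$. Let $c=b\tp(AA\tp)^{-1}b$. Then $y=0$ is
close to the central path when the barrier coefficient is a large constant times
$\sqrt c$. Also $\opt\ge\sqrt c$, so it suffices to reduce this coefficient by a
factor $O(m/\eps)$. Short-step path following \cite{Renegar,NN} does this in
$O(\sqrt m\log(m/\eps))$ Newton steps. Each step solves a system in $AXA\tp$ for
a positive diagonal matrix $X$.
\end{remark}

We can now return to the question of geometric convergence.

\begin{corollary}
\label{cor:geometric}
Consider a scheme for \textup{(BP)} that stores polynomially many bits, and whose
initialization and iterations are in $\NC$. Suppose that on every instance it
reaches relative error $\eps$ within $R(m)\log(m/\eps)$ iterations. Then $R$ is
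not polylogarithmic unless $\PP=\NC$. Under \textup{(S)}, $R(m)$ is not
$O(m^{1/2-\gamma})$ for any $\gamma>0$.
\end{corollary}
\begin{proof}
Take $\eps=m^{-1/2}$. The first claim follows from Theorem~\ref{thm:main},
because circuit evaluation is $\PP$-complete \cite{Ladner}. The second follows
from Theorem~\ref{thm:lower}.
\end{proof}

The dissipation minimization problem has the same value as (BP)
\cite[Section~3]{Bonifaci}, so the corollary applies equally to schemes that
minimize the dissipation potential. It is a worst-case statement, and does not
conflict with fast convergence on random instances. Since $n\le m$, the corollary
also shows that under (S) the exponent of the rank in the bound of Lee and
Sidford \cite{LS} is optimal.

\subsection{Zero-sum games and packing programs}

Packing linear programs can be approximated in depth polynomial in $1/\eps$ and
in the logarithm of the input size \cite{LN}. The certificate
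\eqref{eq:certificate} shows that the dependence on $1/\eps$ cannot be made
polylogarithmic unless $\PP=\NC$.

\begin{corollary}
\label{cor:games}
The following problems are $\PP$-hard under $\NC$ reductions:
\begin{enumerate}
\item[(i)] approximating the value of an $m\times m$ zero-sum game with payoffs
in $[-1,1]$ to additive error $1/m$;
\item[(ii)] approximating $\max\{\mathbf 1\tp y: By\le\mathbf 1,\ y\ge0\}$, where
$B\in[1,3]^{m\times m}$, to relative error $1/m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Given a circuit, build the list $\cU$ with $\delta=1$. Let $\mathcal G$ consist
of all the functions $[V(\sigma)=a]$ for $V\in\cU$, the functions $-\varphi_t$,
and $\sigma_T-1$. Their Fourier expansions can be computed in $\NC$. The
coefficients lie in $[-1,1]$, and the number $d$ of nonconstant characters that
occur is polynomial in $T$. Replacing each of these characters $\chi_\alpha$ by
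a real variable $z_\alpha$ turns each $g\in\mathcal G$ into an affine function
$\tilde g$ on $\R^d$.

In the game, the maximizer chooses a vertex $z$ of the ball
$\{z:\|z\|_1\le d\}$, the minimizer chooses $g\in\mathcal G$, and the payoff is
$\tilde g(z)/(d+1)$. The value is
\[
\frac{1}{d+1}\,\max_{\|z\|_1\le d}\ \min_{g\in\mathcal G}\ \tilde g(z).
\]
If $\tau_T=1$, the point $z_\alpha=\chi_\alpha(\tau)$ shows that the value is
nonnegative. If $\tau_T=0$, then \eqref{eq:certificate} expresses the constant
$-\kappa$ as a nonnegative combination of the functions in $\mathcal G$, with
total weight $T^{O(1)}$. By uniqueness of Fourier expansions, the functions
$\tilde g$ satisfy the same identity. So the value is at most $-T^{-O(1)}$.
Duplicating rows and columns until the matrix is square and $1/m$ is small
compared with this gap proves (i).

For (ii), add $2$ to every payoff to obtain $B$, with one row for each strategy
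of the maximizer. The value of the packing program is the reciprocal of the value
of the game $B$.
\end{proof}

\section{Conclusions}

We showed that $T$ steps of a computation with small memory can be encoded in a
basis pursuit problem with about $T^2$ variables and a relative gap of about
$1/T$. Unless all such computations can be sped up polynomially in parallel,
$1/2$ is therefore the best exponent of $m$ for geometrically convergent methods,
both for $\ell_1$-norm minimization and for linear programming. An analysis of
IRLS that gives a better rate will have to rely on properties of the instance.

Two questions remain. Our bound does not show that the factor $\log(1/\eps)$ must
multiply $\sqrt m$ when $\eps$ is exponentially small. It also says nothing about
constant $\eps$, where the methods of \cite{Chin,EV} use about $m^{1/3}$
iterations.

\end{document}
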